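\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\ab}{\mathfrak{a}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HS}{\mathcal{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Rz}{\mathcal{R}}
\newcommand{\Iw}{\boldsymbol{A}}
\newcommand{\cfunc}{\mathbf{c}}
\newcommand{\schwartz}{\mathscr{S}}
\newcommand{\HC}{\mathscr{C}(K\backslash G/K)}
\newcommand{\Ad}{\operatorname{Ad}}

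\title[Riesz Transforms on Iwasawa Groups]{Riesz Transforms on Iwasawa $NA$ Groups of Arbitrary Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the first-order Riesz transforms of the distinguished Laplacian on the Iwasawa group $NA$ of a noncompact semisimple Lie group are bounded on $L^p$ for all $1<p<\infty$, in every real rank. For $p>2$ this was known in rank one. The same conclusion holds for the first derivatives of every operator whose Harish-Chandra symbol function satisfies homogeneous estimates of order $-1$.
\end{abstract}

\maketitle

\section{Introduction}

On $\R^n$, the $L^p$-boundedness of the Riesz transforms $\partial_i(-\Delta)^{-1/2}$ says that the two natural ways of measuring one derivative agree:
\[
\|\nabla f\|_p\asymp\|(-\Delta)^{1/2}f\|_p\,,\qquad 1<p<\infty\,.
\]
Both sides make sense on a connected Lie group with a left-invariant Laplacian and a right Haar measure. The local form of the equivalence always holds \cite{Bakry}, which takes care of Laplacians with a spectral gap. Groups of polynomial growth were treated by Alexopoulos \cite{Alexopoulos}. This leaves the amenable groups of exponential growth, which have neither a spectral gap nor a doubling measure.

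The standard examples are the groups $S=NA$ in the Iwasawa decomposition of a noncompact semisimple Lie group $G$. An orthonormal frame $Z_1,\dots,Z_n$ of left-invariant vector fields on $S\cong G/K$ defines the \emph{distinguished Laplacian} $L=-\sum Z_i^2$. The question studied in this paper is the following: are the \emph{Riesz transforms} $Z_iL^{-1/2}$ bounded on $L^p(S)$ for all $1<p<\infty$?

In \emph{real rank one} the answer was found in stages. Gaudry and Sj\"ogren treated second-order transforms in \cite{GS96}, and one first-order transform on the affine group of the line in \cite{GS99}. Hebisch and Steger \cite{HebischSteger} built a Calder\'on--Zygmund theory that gives the range $p\leq2$ on $ax+b$ groups. It does not reach $p>2$, because the adjoint transforms need not map the Hardy space to $L^1$ \cite{SV}. That range was obtained twenty years later by Martini \cite{Martini}, by means of operator-valued multipliers on $N$. His result was extended to rank-one extensions of Carnot groups by Martini and Plewa \cite{MartiniPlewa}, and in 2026 to Damek--Ricci spaces by Liu and Martini \cite{LiuMartini}, which completed the rank-one case.

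In \emph{higher rank}, a preprint of Hebisch \cite{Hebisch} addresses the range $p\leq 2$ and the spectral multipliers of $L$. We know of no result for any $p>2$ when $G$ is simple of real rank at least two, even for $SL(3,\R)$. Here the question is answered for every $G$. See Theorem \ref{thm-riesz} and Corollary \ref{cor-riesz} for the precise statements.

\begin{theorem*}
Let $G$ have any real rank, and let $1<p<\infty$. The operators $Z_iL^{-1/2}$ and $Z_iL^{-1}Z_j$ are bounded on $L^p(S)$, and $\sum_i\|Z_if\|_p\asymp\|L^{1/2}f\|_p$.
\end{theorem*}

Our starting point is the recent work of Hans \cite{Hans} on equivariant pseudodifferential operators on $G/K$. It describes them by their \emph{Harish-Chandra symbol functions} $m$ on $\ab^*$. Their kernels are bounded by multiples of the spherical function $\varphi_0$ through two decompositions: a dyadic one of the symbol, and a cut-off of its Abel transform, following Anker \cite{Anker92}. Since $L$ is conjugate to a shift of the Laplace--Beltrami operator, each symbol $m$ also defines an operator $m(D)$ on $S$, and $L^{-1/2}$ has the symbol $|\lambda|^{-1}$. The symbols in \cite{Hans} are smooth, and the issue there is large $\lambda$. We apply the same two decompositions near $\lambda=0$, and obtain the following more general result (Theorem \ref{thm-symbols}).

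\begin{theorem*}
Let $m$ be a Weyl-invariant function with $|\partial^\beta m(\lambda)|\lesssim_\beta|\lambda|^{r-|\beta|}$ for all $\beta$ and all $\lambda\neq0$, and let $1<p<\infty$. If $r=0$, then $m(D)$ is bounded on $L^p(S)$. If $r=-1$, then $Z_i\,m(D)$ is bounded on $L^p(S)$.
\end{theorem*}

The bound by $\varphi_0$ shows that the dyadic pieces of a symbol are dominated by the heat semigroup. This allows us to divide each piece by the symbol of an explicit averaging operator built from $\varphi_0$, and to let the derivative fall on that operator. The main observation is that, in a direction from the positive Weyl chamber, this derivative is \emph{of one sign} up to a multiple of the heat kernel. A one-sided bound is enough to run the bootstrap argument of Nagel, Stein and Wainger \cite{NSW} and Duoandikoetxea and Rubio de Francia \cite{DR}. The $L^2$ input for that argument comes from an energy identity, modelled on Savar\'e's method for the Dirichlet problem in Lipschitz domains \cite{Savare}. No Fourier analysis on $N$ is needed, and none of the rank-one results is used. The method gives no information at $p=1$.

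\section{Spherical Analysis on the Iwasawa Group}

This section fixes notation and collects the facts about $G/K$ that will be used. Our general reference is \cite{Helgason}.

\subsection{The group $S$ and its Laplacian}
Let $G$ be a connected noncompact semisimple Lie group with finite center. Fix a Cartan decomposition $\g=\mathfrak k\oplus\p$ and an Iwasawa decomposition $G=NAK$, and define $\Iw(g)\in\ab$ by $g\in N\exp(\Iw(g))K$. We write $\Sigma^+$ for the positive restricted roots, $\Sigma_0^+$ for the indivisible ones, $\ab^+$ for the positive chamber, $W$ for the Weyl group and $\rho$ for the half-sum of the positive roots with multiplicity. The Killing form $B$ gives the metric on $G/K$, and $|g|$ is the distance from $eK$ to $gK$. Put
\[
n=\dim G/K,\qquad a=\dim\ab,\qquad \nu=a+2|\Sigma_0^+|\,.
\]

We identify $S=NA$ with $G/K$, and we abbreviate the character $s\mapsto e^{\rho(\Iw(s))}$ of $S$ to $e^\rho$. In the coordinates $s=v\exp H$, with $v\in N$ and $H\in\ab$, the right and left Haar measures are
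\[
d_rs=dv\,dH,\qquad d_\ell s=e^{-2\rho(H)}\,dv\,dH\,.
\]
The second is the Riemannian measure of $G/K$. Throughout, $L^p$ means $L^p(S,d_rs)$. The right translations $\pi(s)f(x)=f(xs)$ form a representation of $S$ by isometries of every $L^p$. Its derivative is the action of $\s=\ab\oplus\n$ by left-invariant vector fields. The operator $U_H=\pi(\exp H)$ is the translation by $H$ in the $\ab$-coordinate.

Give $\s$ the inner product of $T_{eK}(G/K)$. Choose an orthonormal basis $Z_1,\dots,Z_n$ such that $Z_i\in\ab$ for $i\leq a$, and $Z_i$ lies in a root space $\g_{\alpha_i}$, $\alpha_i\in\Sigma^+$, for $i>a$. Setting $\alpha_i=0$ for $i\leq a$, we have
\begin{equation}\label{eqn-commutation}
Z_iU_H=e^{-\alpha_i(H)}\,U_HZ_i\,.
\end{equation}
The distinguished Laplacian is related to the Laplace--Beltrami operator $\Delta$ by
\begin{equation}\label{eqn-conjugation}
L=-\sum_{i=1}^n Z_i^2=e^{-\rho}\circ(-\Delta-|\rho|^2)\circ e^{\rho}\,;
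\end{equation}
see \cite{CGHM}. It is essentially self-adjoint on $C_c^\infty(S)\subset L^2$. Its quadratic form is
\[
\E(f)=\sum_i\|Z_if\|_2^2=\|L^{1/2}f\|_2^2\,,
\]
defined on all $f\in L^2$ with $Z_1f,\dots,Z_nf\in L^2$. By the Plancherel theorem for $G/K$, $L$ is injective. So for $Z\in\s$ the Riesz transform $\Rz_Z=ZL^{-1/2}$ extends to a bounded operator on $L^2$.

\subsection{Spherical functions and the Abel transform}
For $\lambda\in\ab^*$, let $\varphi_\lambda(g)=\int_Ke^{(i\lambda+\rho)(\Iw(kg))}\,dk$. The spherical transform of a bi-$K$-invariant function $k$ and its inverse are
\[
\HS k(\lambda)=\int_S k\,\varphi_\lambda\,d_\ell s,\qquad
k(x)=c_G\int_{\ab^*}\HS k(\lambda)\,\varphi_{-\lambda}(x)\,|\cfunc(\lambda)|^{-2}\,d\lambda\,.
\]
Let $h_t$ be the kernel of $e^{t\Delta}$.

\begin{lemma}\label{lem-spherical}
The following hold for $\lambda\in\ab^*$ and $g,x\in G$.
\begin{enumerate}
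\item[(i)] $|\partial_\lambda^\beta\varphi_\lambda(x)|\leq|x|^{|\beta|}\varphi_0(x)$ and $|\varphi_\lambda(x)-\varphi_0(x)|\leq|\lambda|\,|x|\,\varphi_0(x)$.
\item[(ii)] $\varphi_0(g^{-1}x)=\int_Ke^{\rho(\Iw(kg))}e^{\rho(\Iw(kx))}\,dk$.
\item[(iii)] $|\cfunc(\lambda)|^{-2}\lesssim|\lambda|^{\nu-a}(1+|\lambda|)^{n-a}$.
\item[(iv)] $\int_{|s|\leq R}\varphi_0(s)^2\,d_\ell s\asymp R^\nu$ for $R\geq\frac12$.
\item[(v)] $e^{t|\rho|^2}h_t(x)\asymp t^{-\nu/2}\varphi_0(x)$ for $t\geq1$ and $|x|\leq\sqrt t$.
\end{enumerate}
\end{lemma}

Part (i) follows from $|\Iw(kx)|\leq|x|$. Part (ii) is \cite[Chapter IV, Lemma 4.4]{Helgason}, and (iii) follows from the Gindikin--Karpelevich formula. Part (iv) follows, in polar coordinates, from Anker's estimate \cite{Anker87}
\[
\varphi_0(\exp H)\asymp e^{-\rho(H)}\prod_{\alpha\in\Sigma_0^+}(1+\alpha(H)),\qquad H\in\overline{\ab^+}.
\]
Part (v) is a special case of the two-sided heat kernel estimate of Anker and Ji \cite{AnkerJi}.

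The \emph{Abel transform} $\A k(H)=e^{-\rho(H)}\int_Nk(v\exp H)\,dv$ satisfies
\[
\HS k(\lambda)=\int_\ab\A k(H)\,e^{i\lambda(H)}\,dH\,.
\]
Let $\HC$ be the space of smooth bi-$K$-invariant functions all of whose left and right derivatives are $O\big(\varphi_0(x)(1+|x|)^{-M}\big)$ for every $M$.

\begin{theorem}[{\cite{Anker91}}]\label{thm-abel}
The maps $\HS:\HC\to\schwartz(\ab^*)^W$ and $\A:\HC\to\schwartz(\ab)^W$ are topological isomorphisms. If $\A k$ is supported in $\{|H|\leq R\}$, then $k$ is supported in $\{|x|\leq R\}$.
\end{theorem}

\subsection{Symbols as operators on $S$}
For $\kappa\in L^1(d_\ell)$, put $\pi(\kappa)=\int_S\kappa(s)\pi(s)\,d_\ell s$. Then
\begin{equation}\label{eqn-young}
\|\pi(\kappa)\|_{p\to p}\leq\|\kappa\|_{L^1(d_\ell)}\qquad(1\leq p\leq\infty).
\end{equation}
For $Z\in\s$, let $Z^\sharp\kappa(s)=\frac{d}{dt}\big|_{t=0}\kappa(\exp(-tZ)s)$. If $\kappa$ is smooth and $\kappa,Z^\sharp\kappa\in L^1(d_\ell)$, then left-invariance of $d_\ell s$ gives
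\begin{equation}\label{eqn-derivative}
Z\pi(\kappa)=\pi(Z^\sharp\kappa),\qquad\int_SZ^\sharp\kappa\,d_\ell s=0\,.
\end{equation}
For a bi-$K$-invariant function $k\geq0$, averaging over $K$ gives
\begin{equation}\label{eqn-mass}
\int_Se^\rho\,k\,d_\ell s=\int_S\varphi_0\,k\,d_\ell s\,.
\end{equation}

A bounded $W$-invariant function $m$ on $\ab^*$ defines a multiplier operator $T_m$ on $L^2(G/K)$. We choose the sign convention in which $T_mF(x)=\int_GF(xg)\,\HS^{-1}m(g)\,dg$ for $m\in\schwartz(\ab^*)^W$, and we define
\[
m(D)=e^{-\rho}\circ T_m\circ e^\rho\,.
\]
The map $m\mapsto m(D)$ is multiplicative, and $\|m(D)\|_{2\to2}\leq\|m\|_\infty$. By \eqref{eqn-conjugation}, the symbol $F(|\lambda|^2)$ gives the operator $F(L)$. Moreover,
\begin{equation}\label{eqn-kernel}
m(D)=\pi(e^\rho\,\HS^{-1}m)\qquad\text{for }m\in\schwartz(\ab^*)^W.
\end{equation}
For such $m$, both $m(D)$ and $Zm(D)$ are bounded on every $L^p$. Indeed, their kernels are $O\big(e^\rho\varphi_0(1+|s|)^{-\nu-1}\big)$, which is integrable by \eqref{eqn-mass} and Lemma \ref{lem-spherical}(iv).

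In particular, $P_t=e^{-tL}=\pi(e^{t|\rho|^2}e^\rho h_t)$ has a positive kernel of mass one. So $(P_t)$ is a symmetric Markov semigroup.

\section{Square Functions}

In this section we recall what is needed about $(P_t)$, and then put the bootstrap argument of \cite{NSW,DR} in a form suited to one-sided bounds. Estimates for sequences are always proved for finitely many terms and for functions in $L^2\cap L^q$, with constants independent of the number of terms.

\subsection{The heat semigroup}
For $l\in\Z$, put $Q_l=P_{4^l}-P_{4^{l+1}}$. Since $L$ is injective, $\sum_lQ_l=I$ strongly on $L^2$.

\begin{theorem}\label{thm-semigroup}
Let $1<q<\infty$.
\begin{enumerate}
\item[(i)] $\|\sup_{t>0}P_t|f|\|_q\lesssim\|f\|_q$.
\item[(ii)] $\|(\sum_l|Q_lf|^2)^{1/2}\|_q\lesssim\|f\|_q$.
\item[(iii)] For $c>0$ large enough, $Z(c+L)^{-1/2}$ is bounded on $L^q$ for all $Z\in\s$.
\end{enumerate}
\end{theorem}

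Part (i) is Stein's maximal theorem \cite[Chapter III]{Stein}. For (ii), every sum $\sum\pm Q_l$ has the form $L\int_0^\infty b(t)P_t\,dt$ with $|b|\leq1$. Such operators are uniformly bounded on $L^q$ by \cite[Chapter IV]{Stein}, and Khintchine's inequality applies. Part (iii) is Bakry's theorem \cite{Bakry} for complete weighted manifolds whose Bakry--\'Emery tensor is bounded below. Here that tensor is left-invariant, so the hypothesis holds.

We call a sequence of operators $(V_j)$ \emph{$\ell^2$-bounded on $L^q$} if
\[
\Big\|\Big(\sum_j|V_jf_j|^2\Big)^{1/2}\Big\|_q\lesssim\Big\|\Big(\sum_j|f_j|^2\Big)^{1/2}\Big\|_q\,.
\]
This holds if and only if $(V_j^*)$ is $\ell^2$-bounded on $L^{q'}$.

\begin{lemma}\label{lem-positive}
Let the operators $V_j$ preserve positivity and be uniformly bounded on $L^1$ and $L^\infty$. If $f\mapsto\sup_jV_j|f|$ is bounded on $L^q$ for some $1<q<\infty$, then $(V_j)$ is $\ell^2$-bounded on $L^s$ for $\frac{2q}{q+1}\leq s\leq2$.

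In particular, $(P_{t_j})$ is $\ell^2$-bounded on $L^s$ for $1<s<\infty$, uniformly in the choice of the times $t_j$.
\end{lemma}

\begin{proof}
The map $(f_j)\mapsto(V_jf_j)$ is bounded on $L^1(\ell^1)$. It is bounded on $L^q(\ell^\infty)$ because $|V_jf_j|\leq V_j(\sup_i|f_i|)$. Interpolation at the midpoint gives $L^s(\ell^2)$ with $s=2q/(q+1)$, and interpolation with $L^2(\ell^2)$ gives the stated range. The last assertion follows from Theorem \ref{thm-semigroup}(i) for $s\leq2$, and by duality for $s\geq2$.
\end{proof}

\subsection{Operators with a one-sided bound}

\begin{definition}\label{defn-orthogonal}
A sequence $(V_j)_{j\geq0}$ of bounded operators on $L^2$ is \emph{almost orthogonal} if there are operators $(E_l)_{l\in\Z}$ such that $\sum_lE_l=I$ strongly on $L^2$, $\|(\sum_l|E_lf|^2)^{1/2}\|_q\lesssim\|f\|_q$ for all $1<q<\infty$, and
\begin{equation}\label{eqn-orthogonal}
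\sum_j\|V_jE_{j+i}f\|_2^2\lesssim2^{-|i|}\,\|f\|_2^2\qquad\text{for all }i\in\Z.
\end{equation}
\end{definition}

\begin{lemma}\label{lem-square}
If $(V_j)$ is almost orthogonal, then its square function $f\mapsto(\sum_j|V_jf|^2)^{1/2}$ is bounded on $L^2$. If $(V_j)$ is also $\ell^2$-bounded on $L^s$ for some $1<s<\infty$, then the square function is bounded on $L^q$ for all $q$ strictly between $s$ and $2$.
\end{lemma}

\begin{proof}
The map $f\mapsto(V_jf)_j$ is the sum over $i\in\Z$ of the maps $f\mapsto(V_jE_{j+i}f)_j$. The $i$-th map has norm $O(2^{-|i|/2})$ from $L^2$ to $L^2(\ell^2)$. Under the second hypothesis, it has norm $O(1)$ from $L^s$ to $L^s(\ell^2)$. Interpolate and sum over $i$.
\end{proof}

\begin{lemma}[Bootstrap]\label{lem-bootstrap}
Let $(V_j)$ be almost orthogonal and uniformly bounded on $L^1$ and $L^\infty$. Suppose there are a constant $C>0$ and times $t_j$ such that every $V_j+CP_{t_j}$ preserves positivity. Then $(V_j)$ is $\ell^2$-bounded on $L^s$ for all $1<s\leq2$.
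\end{lemma}

\begin{proof}
Let $J$ be the set of $q\in(1,2]$ for which the square function of $(V_j)$ is bounded on $L^q$. It contains $2$. Let $q\in J$. Since
\[
\sup_j\,(V_j+CP_{t_j})|f|\leq\Big(\sum_j\big|V_j|f|\big|^2\Big)^{1/2}+C\sup_{t>0}P_t|f|\,,
\]
Lemma \ref{lem-positive} applies to $(V_j+CP_{t_j})$. Subtracting $(CP_{t_j})$, we find that $(V_j)$ is $\ell^2$-bounded on $L^s$ for $\frac{2q}{q+1}\leq s\leq 2$. By Lemma \ref{lem-square}, $J$ then contains $(\frac{2q}{q+1},2]$. So $q_0=\inf J$ satisfies $q_0\leq\frac{2q_0}{q_0+1}$, which forces $q_0=1$. Letting $q\to1$ in $J$ proves the lemma.
\end{proof}

\section{Estimates at Low Frequency}

This section contains the three estimates that are specific to $S$. The first dominates an operator with a dilated symbol by the heat semigroup. The second is the one-sided derivative bound, and the third is a gain of regularity in $L^2$.

\subsection{Kernels of dilated symbols}
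The next theorem is the low-frequency counterpart of the kernel estimate in \cite[\S5]{Hans}, and it is proved by the same cut-off on $\ab$. For functions of $L$, the $L^1$ bounds that it implies go back to \cite{CGHM}.

\begin{theorem}\label{thm-kernel}
Let $\mathscr B$ be a bounded subset of $\schwartz(\ab^*)^W$. For $u\in\mathscr B$ and $R\geq1$, let $k_{u,R}=\HS^{-1}(u(R\,\cdot))$. Then, for all $M\geq0$,
\[
|k_{u,R}(x)|\lesssim_{M,\mathscr B}R^{-\nu}\,\varphi_0(x)\,(1+|x|/R)^{-M}.
\]
\end{theorem}

\begin{proof}
For any $u\in\schwartz(\ab^*)^W$, the inversion formula and Lemma \ref{lem-spherical}(i),(iii) give
\begin{equation}\label{eqn-trivial}
|k_{u,R}(x)|\lesssim R^{-\nu}\varphi_0(x)\int_{\ab^*}|u(\lambda)|\,(1+|\lambda|)^{\nu+n}\,d\lambda\,.
\end{equation}
This settles the case $|x|\leq R$.

Now let $|x|=\tau R$ with $\tau\geq1$. Write $u(\lambda)=\int_\ab\ell(H)e^{i\lambda(H)}dH$, so that $\A k_{u,R}=R^{-a}\ell(\cdot/R)$. Fix a radial $\omega\in C_c^\infty(\ab)$ that equals $1$ for $|H|\leq\frac12$ and $0$ for $|H|\geq\frac34$, and split
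\[
\ell=\omega(\cdot/\tau)\,\ell+\ell_\tau\,.
\]
The first term contributes to $\A k_{u,R}$ a function supported in $\{|H|\leq\frac34|x|\}$. By Theorem \ref{thm-abel}, it contributes nothing to $k_{u,R}(x)$. So $k_{u,R}(x)=k_{u_\tau,R}(x)$, where $u_\tau$ is the Fourier transform of $\ell_\tau$. The function $\ell_\tau$ vanishes for $|H|\leq\tau/2$, and the derivatives of $\omega(\cdot/\tau)$ are uniformly bounded. Hence every Schwartz seminorm of $\ell_\tau$, and so of $u_\tau$, is $O(\tau^{-M})$ uniformly on $\mathscr B$. It remains to apply \eqref{eqn-trivial} to $u_\tau$.
\end{proof}

We write $u(RD)$ for the operator with the symbol $u(R\,\cdot)$.

\begin{corollary}\label{cor-domination}
The operators $u(RD)$, with $u\in\mathscr B$ and $R\geq1$, are uniformly bounded on $L^p$ for $1\leq p\leq\infty$. Every sequence of them is $\ell^2$-bounded on $L^p$ for $1<p<\infty$.
\end{corollary}

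\begin{proof}
Put $\beta_R=R^{-\nu}e^\rho\varphi_0\,\mathbf 1_{\{|s|\leq R\}}$. By Lemma \ref{lem-spherical}(v),
\begin{equation}\label{eqn-ball-heat}
\pi(\beta_R)f\leq C\,P_{R^2}f\qquad\text{for }f\geq0\text{ and }R\geq1.
\end{equation}
Theorem \ref{thm-kernel} with $M=\nu+1$ gives $e^\rho|k_{u,R}|\lesssim\sum_{i\geq0}2^{-i}\beta_{2^iR}$. By \eqref{eqn-kernel}, therefore,
\[
|u(RD)f|\lesssim\sum_{i\geq0}2^{-i}P_{4^iR^2}|f|\,.
\]
Both claims follow, the second by Lemma \ref{lem-positive}.
\end{proof}

\subsection{Averaging operators with a one-sided derivative}

\begin{construction}\label{con-average}
Fix $F\in C^\infty(\R)$ with $0\leq F\leq1$, $F=1$ on $(-\infty,\frac14]$ and $F=0$ on $[1,\infty)$. For $R\geq1$, put
\[
\Phi=e^\rho\varphi_0,\qquad F_R(s)=F(|s|^2/R^2),\qquad\kappa_R=R^{-\nu}\,\Phi\,F_R,\qquad B_R=\pi(\kappa_R)\,.
\]
Then $\kappa_R\in C_c^\infty(S)$. By \eqref{eqn-kernel}, $B_R=b_R(D)$, where
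\[
b_R(\lambda)=R^{-\nu}\int_SF_R\,\varphi_0\,\varphi_\lambda\,d_\ell s\,.
\]
\end{construction}

\begin{lemma}\label{lem-division}
The functions $b_R$ are uniformly bounded on $\ab^*$. On $\{|\lambda|\leq\frac34\}$, the $W$-invariant functions $1/b_R(\lambda/R)$ are smooth, and each of their derivatives is bounded uniformly in $R\geq1$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem-spherical}(iv), $b_R(0)\asymp1$. By Lemma \ref{lem-spherical}(i), the function $b_R(\cdot/R)$ and all its derivatives are bounded by $b_R(0)$, and $|b_R(\lambda/R)-b_R(0)|\leq|\lambda|\,b_R(0)$.
\end{proof}

\begin{lemma}[One-sided bound]\label{lem-one-sided}
There is a constant $C$ such that the following hold for all $R\geq1$.
\begin{enumerate}
\item[(i)] $\|Z^\sharp\kappa_R\|_{L^1(d_\ell)}\leq C|Z|$ for $Z\in\s$.
\item[(ii)] $-R\,\xi^\sharp\kappa_R\geq-C|\xi|\,\beta_R$ pointwise, for $\xi\in\overline{\ab^+}$.
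\item[(iii)] $\|H^\sharp\kappa_R\|_{L^1(d_\ell)}\leq C|H|/R$ for $H\in\ab$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $H_\rho\in\ab$ be dual to $\rho$. Since $\ab$ is $B$-orthogonal to $\n$ and to $\mathfrak k$, the derivative of $\rho(\Iw(k\exp tZ))$ at $t=0$ is $B(H_\rho,\Ad(k)Z)$. Differentiating Lemma \ref{lem-spherical}(ii) along $g=\exp tZ$ therefore gives
\begin{equation}\label{eqn-Phi}
Z^\sharp\Phi(s)=e^{\rho(\Iw(s))}\int_K B\big(H_\rho,\Ad(k)Z-Z\big)\,e^{\rho(\Iw(ks))}\,dk\,.
\end{equation}
In particular, $|Z^\sharp\Phi|\lesssim|Z|\,\Phi$. The curve $\exp(tZ)K$ has speed $|Z|$, so $t\mapsto|\exp(-tZ)s|$ is $|Z|$-Lipschitz. Hence
\begin{equation}\label{eqn-FR}
|Z^\sharp F_R|\lesssim|Z|\,R^{-1}\,\mathbf 1_{\{|s|\leq R\}}\,.
\end{equation}
So $|Z^\sharp\kappa_R|\lesssim|Z|\beta_R$. By \eqref{eqn-mass} and Lemma \ref{lem-spherical}(iv), $\|\beta_R\|_{L^1(d_\ell)}\asymp1$, and (i) follows.

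Let $\xi\in\overline{\ab^+}$. By Kostant's convexity theorem \cite{Kostant}, the orthogonal projection of $\Ad(k)\xi$ to $\ab$ lies in the convex hull of $W\xi$. Since $\rho(w\xi)\leq\rho(\xi)$ for all $w\in W$, the integrand in \eqref{eqn-Phi} is nonpositive for $Z=\xi$. Thus
\[
\xi^\sharp\Phi\leq0\,.
\]
The product rule gives $-R\,\xi^\sharp\kappa_R\geq-R^{1-\nu}\,\Phi\,\xi^\sharp F_R$, and (ii) follows from \eqref{eqn-FR}.

By \eqref{eqn-derivative}, $\xi^\sharp\kappa_R$ has integral zero, so its $L^1$-norm is twice that of its positive part. By (ii), this is $O(|\xi|/R)$. Since $\overline{\ab^+}$ contains a basis of $\ab$, (iii) follows by linearity.
\end{proof}

A quantitative form of Mautner's argument carries (iii) over to the directions in $\n$, at the cost of a logarithm.

\begin{lemma}\label{lem-mautner}
For $Z\in\s$, $R\geq1$ and $1\leq p\leq\infty$,
\[
\|ZB_1B_R\|_{p\to p}\lesssim_Z R^{-1}\log(2R)\,.
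\]
\end{lemma}

\begin{proof}
All norms in this proof are operator norms on $L^p$. For $Y\in\s$ we have $\pi(\exp Y)-I=\int_0^1\pi(\exp tY)\,Y\,dt$. So Lemma \ref{lem-one-sided}(i),(iii), together with \eqref{eqn-young} and \eqref{eqn-derivative}, gives
\[
\|(\pi(\exp Y)-I)B_R\|\lesssim|Y|,\qquad\|(U_H-I)B_R\|\lesssim|H|/R\,.
\]
Choose $\xi\in\ab$ with $\alpha(\xi)\geq1$ for all $\alpha\in\Sigma^+$, and put $h=\exp((\log R)\xi)$. For $Y\in\n$, the vector $Y'=\Ad(h^{-1})Y$ satisfies $|Y'|\leq|Y|/R$, and
\[
\pi(\exp Y)-I=(\pi(\exp Y)-I)(I-\pi(h))+\pi(h)(\pi(\exp Y')-I)\,.
\]
Hence $\|(\pi(\exp Y)-I)B_R\|\lesssim(\log R+|Y|)/R$. Writing $s=\exp Y\exp H$, we obtain $\|(\pi(s)-I)B_R\|\lesssim R^{-1}\log(2R)$ for all $s$ in the compact support of $\kappa_1$. Finally, by \eqref{eqn-derivative},
\[
ZB_1B_R=\int_SZ^\sharp\kappa_1(s)\,(\pi(s)-I)B_R\,d_\ell s\,.\qedhere
\]
\end{proof}

\subsection{A gain of half a derivative in $L^2$}
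Translation in a direction from $\overline{\ab^+}$ does not increase the energy $\E$. As in \cite{Savare}, this monotonicity yields extra regularity.

\begin{lemma}\label{lem-energy}
Let $f$ be in the domain of $L$, and put $\mathcal N(f)=\|Lf\|_2\,\|L^{1/2}f\|_2$. Then
\begin{enumerate}
\item[(i)] $\|Zf\|_2^2\lesssim|Z|^2\,\mathcal N(f)$ for $Z\in\n$;
\item[(ii)] $\|(U_H-I)Zf\|_2^2\lesssim|H|\,|Z|^2\,\mathcal N(f)$ for $Z,H\in\ab$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi\in\overline{\ab^+}$ and $g=U_\xi f-f$. By \eqref{eqn-commutation}, $g$ is in the form domain, and $\E(U_\xi f)=\sum_ie^{-2\alpha_i(\xi)}\|Z_if\|_2^2$. On the other hand, $\E(f+g)=\E(f)+2\operatorname{Re}\langle Lf,g\rangle+\E(g)$. Since $\|g\|_2\leq\|\xi f\|_2\leq|\xi|\,\|L^{1/2}f\|_2$, we get
\begin{equation}\label{eqn-energy}
\E(g)+\sum_i\big(1-e^{-2\alpha_i(\xi)}\big)\|Z_if\|_2^2=-2\operatorname{Re}\langle Lf,g\rangle\leq2|\xi|\,\mathcal N(f)\,.
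\end{equation}
All terms on the left are nonnegative. A fixed $\xi\in\ab^+$ gives (i).

For $Z\in\ab$ we have $Zg=(U_\xi-I)Zf$, so \eqref{eqn-energy} gives (ii) for $H\in\overline{\ab^+}$. A general $H$ equals $\xi_1-\xi_2$ with $\xi_1,\xi_2\in\overline{\ab^+}$ of length $O(|H|)$, and $U_H-I=U_{-\xi_2}\big((U_{\xi_1}-I)-(U_{\xi_2}-I)\big)$.
\end{proof}

\section{Riesz Transforms and Homogeneous Symbols on $S$}

We now come to the main results. They all rest on one estimate for sums of dyadic pieces. We state it first, derive its consequences, and prove it in Section \ref{sec-proof}.

\subsection{Statements and consequences}

\begin{definition}\label{defn-symbol}
A \emph{homogeneous Harish-Chandra symbol function of order $r$} is a $W$-invariant function $m\in C^\infty(\ab^*\setminus\{0\})$ such that $|\partial^\beta m(\lambda)|\leq C_\beta|\lambda|^{r-|\beta|}$ for every multi-index $\beta$. If $r=-1$ and $Z\in\s$, then $Zm(D)$ denotes the bounded operator $\Rz_Z\circ(|\lambda|m)(D)$ on $L^2$.
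\end{definition}

Fix a real radial function $\zeta\in C_c^\infty(\ab^*)$ that equals $1$ for $|\lambda|\leq\frac14$ and $0$ for $|\lambda|\geq\frac12$. Put $\eta(\lambda)=\zeta(\lambda)-\zeta(2\lambda)$. This function is supported in the annulus $\Omega=\{\frac18\leq|\lambda|\leq\frac12\}$, and for $\lambda\neq0$,
\[
\sum_{j\geq0}\eta(2^j\lambda)=\zeta(\lambda),\qquad\sum_{j\in\Z}\eta(2^j\lambda)=1\,.
\]

\begin{theorem}\label{thm-dyadic}
Let $(m_j)_{j\geq0}$ be a bounded sequence in $\schwartz(\ab^*)^W$ of functions supported in $\Omega$. Let $Z\in\s$ and $1<p<\infty$. Then the operators
\[
\sum_{j=0}^Jm_j(2^jD)\qquad\text{and}\qquad\sum_{j=0}^J2^j\,Z\,m_j(2^jD)
\]
are bounded on $L^p$, uniformly in $J$.
\end{theorem}

\begin{corollary}\label{cor-low}
Let $m$ be a homogeneous Harish-Chandra symbol function of order $r$, and let $1<p<\infty$. If $r=0$, then $(\zeta m)(D)$ is bounded on $L^p$. If $r=-1$, then $Z(\zeta m)(D)$ is bounded on $L^p$ for every $Z\in\s$.
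\end{corollary}

\begin{proof}
The functions $m_j(\lambda)=2^{jr}\eta(\lambda)\,m(2^{-j}\lambda)$ satisfy the hypothesis of Theorem \ref{thm-dyadic}, and $\zeta m=\sum_{j\geq0}2^{-jr}m_j(2^j\,\cdot)$ away from $0$. After multiplication by $|\lambda|^{-r}$, the partial sums are uniformly bounded. So the operators of Theorem \ref{thm-dyadic} converge strongly on $L^2$ to the operator in question, and Fatou's lemma gives the $L^p$ bound.
\end{proof}

\begin{theorem}\label{thm-riesz}
For every $Z\in\s$ and $1<p<\infty$, the Riesz transform $\Rz_Z=ZL^{-1/2}$ is bounded on $L^p(S,d_rs)$.
\end{theorem}

\begin{proof}
We have $\Rz_ZP_1=Zm(D)$ with $m(\lambda)=e^{-|\lambda|^2}/|\lambda|$. The part $\zeta m$ is covered by Corollary \ref{cor-low}, and $(1-\zeta)m$ is a Schwartz function. So $\Rz_ZP_1$ is bounded on $L^p$.

For the remaining part, take $c$ as in Theorem \ref{thm-semigroup}(iii) and write
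\[
\Rz_Z(I-P_1)=Z(c+L)^{-1/2}\,\big(I-P_1+\psi_1(L)\,\psi_2(L)\big)\,,
\]
where
\begin{align*}
\psi_1(x)&=\sqrt{c+x}-\sqrt x=\frac1{2\sqrt\pi}\int_0^\infty(1-e^{-ct})\,t^{-3/2}\,e^{-tx}\,dt\,,\\
\psi_2(x)&=\frac{1-e^{-x}}{\sqrt x}=\frac1{\sqrt\pi}\int_0^\infty\big(t^{-1/2}-\mathbf 1_{\{t>1\}}(t-1)^{-1/2}\big)\,e^{-tx}\,dt\,.
\end{align*}
Both are Laplace transforms of integrable functions, and each $P_t$ is a contraction of $L^p$. So $\psi_1(L)$ and $\psi_2(L)$ are bounded on $L^p$, and Theorem \ref{thm-semigroup}(iii) finishes the proof.
\end{proof}

\begin{corollary}\label{cor-riesz}
Let $1<p<\infty$. For $Z,Z'\in\s$, the operator $ZL^{-1}Z'=-\Rz_Z\Rz_{Z'}^*$ is bounded on $L^p$. Moreover, $\sum_i\|Z_if\|_p\asymp\|L^{1/2}f\|_p$ for $f\in C_c^\infty(S)$.
\end{corollary}

\begin{proof}
By Theorem \ref{thm-riesz} for $p$ and $p'$, each $\Rz_Z$ and each $\Rz_Z^*$ is bounded on $L^p$. We have $Z_if=\Rz_{Z_i}L^{1/2}f$. Since $\sum_i\Rz_{Z_i}^*\Rz_{Z_i}=I$, we also have $L^{1/2}f=\sum_i\Rz_{Z_i}^*Z_if$.
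\end{proof}

For general symbols, the high frequencies are covered by the main theorem of \cite[\S5.1]{Hans}, which is not used elsewhere in this paper. It states that if $m\in C^\infty(\ab^*)^W$ and $|\partial^\beta m(\lambda)|\lesssim_\beta(1+|\lambda|)^{r-|\beta|}$, then $T_m$ is a H\"ormander pseudodifferential operator of order $r$ whose kernel agrees with an element of $\HC$ outside a compact set.

\begin{theorem}\label{thm-symbols}
Let $m$ be a homogeneous Harish-Chandra symbol function of order $r$, and let $1<p<\infty$. If $r=0$, then $m(D)$ is bounded on $L^p$. If $r=-1$, then $Zm(D)$ is bounded on $L^p$ for every $Z\in\s$.
\end{theorem}

\begin{proof}
By Corollary \ref{cor-low}, only $(1-\zeta)m$ needs attention. By the result just quoted, $T_{(1-\zeta)m}=T'+T_u$, where $u\in\schwartz(\ab^*)^W$ and $T'$ is a properly-supported equivariant pseudodifferential operator of order $r$. The operators $u(D)$ and $Zu(D)$ are bounded on $L^p$.

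Let $V=e^{-\rho}T'e^\rho$ if $r=0$, and $V=Ze^{-\rho}T'e^\rho$ if $r=-1$. This is a pseudodifferential operator of order $0$ on $S$. It commutes with left translations and enlarges supports by a bounded distance. It is $L^p$-bounded on functions supported in a given unit ball. The bound is the same for all unit balls, because a left translation multiplies $d_rs$ by a constant. A partition of unity with bounded overlap completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm-dyadic}}\label{sec-proof}
The argument has six steps. Sums over $j$ run from $0$ to $J$. We put $\theta(\lambda)=e^{-|\lambda|^2}-e^{-4|\lambda|^2}$, so that $Q_j=\theta(2^jD)$, and we note that $\theta$ has no zeros in $\Omega$. By linearity, it is enough to treat $Z\in\n$ and $Z\in\overline{\ab^+}$.

\medskip
\textbf{Step 1: (The sum without a derivative)} The sequence $u_j=m_j/\theta^2$ is bounded in $\schwartz(\ab^*)^W$, and $m_j(2^jD)=Q_j\,u_j(2^jD)\,Q_j$. Hence
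\[
\Big|\sum_j\langle m_j(2^jD)f,g\rangle\Big|\leq\Big\|\Big(\sum_j|u_j(2^jD)Q_jf|^2\Big)^{1/2}\Big\|_p\,\Big\|\Big(\sum_j|Q_jg|^2\Big)^{1/2}\Big\|_{p'}.
\]
By Corollary \ref{cor-domination} and Theorem \ref{thm-semigroup}(ii), this is $\lesssim\|f\|_p\|g\|_{p'}$.

\medskip
\textbf{Step 2: (Directions in $\n$)} Let $Z\in\n$ and $R=2^j$. By Lemma \ref{lem-division}, the functions
\[
v_j(\lambda)=\frac{m_j(\lambda)}{b_1(\lambda/R)\,b_R(\lambda/R)}
\]
form a bounded sequence in $\schwartz(\ab^*)^W$, and $m_j(RD)=B_1B_R\,v_j(RD)$. So Lemma \ref{lem-mautner} and Corollary \ref{cor-domination} give
\[
\|2^jZm_j(2^jD)\|_{q\to q}\lesssim j+1\qquad\text{for }q=1\text{ and }q=\infty\,.
\]
Since $m_j(R\,\cdot)$ is supported in $\{|\lambda|\leq1/R\}$, we have $\mathcal N(m_j(RD)f)\lesssim R^{-3}\|f\|_2^2$. So Lemma \ref{lem-energy}(i) gives
\[
\|2^jZm_j(2^jD)\|_{2\to2}\lesssim2^{-j/2}.
\]
By the Riesz--Thorin theorem, the norm on $L^p$ is $\lesssim(j+1)\,2^{-j/\max(p,p')}$. This is summable, which proves the theorem for $Z\in\n$.

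\medskip
\textbf{Step 3: (Directions in $\ab$: the one-sided bound)} From now on, $Z=\xi\in\overline{\ab^+}$. Define
\[
V_j=-2^j\,\xi\,B_{2^j}P_{4^j}=\pi\big(-2^j\xi^\sharp\kappa_{2^j}\big)\,P_{4^j}\,.
\]
By Lemma \ref{lem-one-sided}(iii), the operators $V_j$ and $V_j^*$ are uniformly bounded on $L^1$ and $L^\infty$. By Lemma \ref{lem-one-sided}(ii) and \eqref{eqn-ball-heat}, for $f\geq0$ we have
\[
V_jf\geq-C'\pi(\beta_{2^j})P_{4^j}f\geq-CP_{2\cdot4^j}f\,,
\]
with $C$ independent of $j$. So $V_j+CP_{2\cdot4^j}$ preserves positivity, and so does its adjoint $V_j^*+CP_{2\cdot4^j}$.

\medskip
\textbf{Step 4: (Almost orthogonality of $V_j$)} We check Definition \ref{defn-orthogonal} with $E_l=Q_l$. The operators $B_R$ commute with $L$ and are uniformly bounded on $L^2$, so
\[
\|V_jQ_lf\|_2\lesssim\|2^jL^{1/2}P_{4^j}Q_lf\|_2\,.
\]
Put $w(x)=\min(x,1/x)$. At a point $\tau>0$ of the spectrum of $L^{1/2}$, the operator on the right is given by a function of size $O(w(2^j\tau)\,w(2^l\tau))$. Since $w\leq1$ and $w(x)w(2^ix)\leq2^{-|i|}$,
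\[
\sum_jw(2^j\tau)^2\,w(2^{j+i}\tau)^2\leq2^{-|i|}\sum_jw(2^j\tau)\lesssim2^{-|i|}.
\]
The spectral theorem now gives \eqref{eqn-orthogonal}.

\medskip
\textbf{Step 5: (Almost orthogonality of $V_j^*$)} Here we use Euclidean analysis on $\ab$. Identify $L^q$ with $L^q(N\times\ab,\,dv\,dH)$, and let $\Pi_l$ be the Fourier multiplier in the variable $H$ with the symbol $\eta(2^l\,\cdot)$. These operators are self-adjoint and sum to $I$. Their square function is bounded on $L^q$ for $1<q<\infty$, by the classical Littlewood--Paley inequality for each fixed $v$. We claim that
\begin{equation}\label{eqn-Pi}
\|\Pi_lV_j\|_{2\to2}\lesssim2^{-|l-j|/2}\qquad(l\in\Z,\ j\geq0).
\end{equation}
Let $g=B_{2^j}P_{4^j}f$, so that $V_jf=-2^j\xi g$. Then $\|g\|_2\lesssim\|f\|_2$ and $\mathcal N(g)\lesssim2^{-3j}\|f\|_2^2$.

Suppose that $l\geq j$. The operator $\Pi_l\xi$ has the symbol $i\lambda(\xi)\eta(2^l\lambda)$, which is $O(2^{-l})$. So $\|\Pi_lV_jf\|_2\lesssim2^{j-l}\|f\|_2$.

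Suppose that $l<j$. Since $\eta(0)=0$, there is a Schwartz function $\chi$ on $\ab$, with integral zero, such that
\[
\Pi_l=\int_\ab\chi(H)\,(U_{2^lH}-I)\,dH\,.
\]
By Lemma \ref{lem-energy}(ii),
\[
\|\Pi_lV_jf\|_2\lesssim2^j\big(2^l\cdot2^{-3j}\big)^{1/2}\|f\|_2=2^{(l-j)/2}\|f\|_2\,.
\]
This proves \eqref{eqn-Pi}.

Put $\widetilde\Pi_l=\Pi_{l-1}+\Pi_l+\Pi_{l+1}$, so that $\Pi_l=\Pi_l\widetilde\Pi_l$. Taking adjoints in \eqref{eqn-Pi}, we obtain
\[
\sum_j\|V_j^*\Pi_{j+i}f\|_2^2\lesssim2^{-|i|}\sum_j\|\widetilde\Pi_{j+i}f\|_2^2\lesssim2^{-|i|}\|f\|_2^2\,.
\]
So $(V_j^*)$ is almost orthogonal, with $E_l=\Pi_l$.

\medskip
\textbf{Step 6: (Conclusion)} By Steps 3, 4 and 5, Lemma \ref{lem-bootstrap} applies to both $(V_j)$ and $(V_j^*)$. Both are therefore $\ell^2$-bounded on $L^s$ for $1<s\leq2$. By duality, $(V_j^*)$ is $\ell^2$-bounded on $L^s$ for all $1<s<\infty$. Lemma \ref{lem-square} and Step 5 then give
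\begin{equation}\label{eqn-final-square}
\Big\|\Big(\sum_j|V_j^*g|^2\Big)^{1/2}\Big\|_q\lesssim\|g\|_q\qquad\text{for all }1<q<\infty\,.
\end{equation}
By Lemma \ref{lem-division}, the functions
\[
y_j(\lambda)=\frac{e^{|\lambda|^2}\,m_j(\lambda)}{b_{2^j}(2^{-j}\lambda)\,\theta(\lambda)}
\]
form a bounded sequence in $\schwartz(\ab^*)^W$, and $2^j\xi\,m_j(2^jD)=-V_j\,y_j(2^jD)\,Q_j$. Therefore
\[
\Big|\sum_j\langle2^j\xi\,m_j(2^jD)f,g\rangle\Big|\leq\Big\|\Big(\sum_j|y_j(2^jD)Q_jf|^2\Big)^{1/2}\Big\|_p\,\Big\|\Big(\sum_j|V_j^*g|^2\Big)^{1/2}\Big\|_{p'}.
\]
The first factor is $\lesssim\|f\|_p$, by Corollary \ref{cor-domination} and Theorem \ref{thm-semigroup}(ii). The second is $\lesssim\|g\|_{p'}$, by \eqref{eqn-final-square}. No constant depends on $J$, so Theorem \ref{thm-dyadic} is proved. \qed

\begin{thebibliography}{CGHM94}

\bibitem[Ale92]{Alexopoulos} G. Alexopoulos, \emph{An application of homogenization theory to harmonic analysis: Harnack inequalities and Riesz transforms on Lie groups of polynomial growth}, Canad. J. Math. 44 (1992).

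\bibitem[Ank87]{Anker87} J.-Ph. Anker, \emph{La forme exacte de l'estimation fondamentale de Harish-Chandra}, C. R. Acad. Sci. Paris S\'er. I 305 (1987).

\bibitem[Ank91]{Anker91} J.-Ph. Anker, \emph{The spherical Fourier transform of rapidly decreasing functions. A simple proof of a characterization due to Harish-Chandra, Helgason, Trombi, and Varadarajan}, J. Funct. Anal. 96 (1991).

\bibitem[Ank92]{Anker92} J.-Ph. Anker, \emph{Sharp estimates for some functions of the Laplacian on noncompact symmetric spaces}, Duke Math. J. 65 (1992).

\bibitem[AJ99]{AnkerJi} J.-Ph. Anker and L. Ji, \emph{Heat kernel and Green function estimates on noncompact symmetric spaces}, Geom. Funct. Anal. 9 (1999).

\bibitem[Bak87]{Bakry} D. Bakry, \emph{\'Etude des transformations de Riesz dans les vari\'et\'es riemanniennes \`a courbure de Ricci minor\'ee}, S\'eminaire de Probabilit\'es XXI, Lecture Notes in Math. 1247, Springer, 1987.

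\bibitem[CGHM94]{CGHM} M. Cowling, S. Giulini, A. Hulanicki and G. Mauceri, \emph{Spectral multipliers for a distinguished Laplacian on certain groups of exponential growth}, Studia Math. 111 (1994).

\bibitem[DR86]{DR} J. Duoandikoetxea and J. L. Rubio de Francia, \emph{Maximal and singular integral operators via Fourier transform estimates}, Invent. Math. 84 (1986).

\bibitem[GS96]{GS96} G. Gaudry and P. Sj\"ogren, \emph{Singular integrals on Iwasawa $NA$ groups of rank $1$}, J. Reine Angew. Math. 479 (1996).

\bibitem[GS99]{GS99} G. Gaudry and P. Sj\"ogren, \emph{Haar-like expansions and boundedness of a Riesz operator on a solvable Lie group}, Math. Z. 232 (1999).

\bibitem[Han26]{Hans} S. Hans, \emph{Complete symbols of equivariant pseudodifferential operators on noncompact symmetric spaces}, arXiv:2608.20313.

\bibitem[Heb18]{Hebisch} W. Hebisch, \emph{Calder\'on--Zygmund decompositions on amenable groups}, arXiv preprint, 2018.

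\bibitem[HS03]{HebischSteger} W. Hebisch and T. Steger, \emph{Multipliers and singular integrals on exponential growth groups}, Math. Z. 245 (2003).

\bibitem[Hel84]{Helgason} S. Helgason, \emph{Groups and Geometric Analysis}, Academic Press, 1984.

\bibitem[Kos73]{Kostant} B. Kostant, \emph{On convexity, the Weyl group and the Iwasawa decomposition}, Ann. Sci. \'Ecole Norm. Sup. (4) 6 (1973).

\bibitem[LM26]{LiuMartini} J. Liu and A. Martini, \emph{Riesz transforms for the distinguished Laplacian on Damek--Ricci spaces and operator-valued multivariate spectral multipliers}, arXiv:2602.02062.

\bibitem[Mar23]{Martini} A. Martini, \emph{Riesz transforms on $ax+b$ groups}, J. Geom. Anal. 33 (2023).

\bibitem[MP24]{MartiniPlewa} A. Martini and P. Plewa, \emph{$L^p$-boundedness of Riesz transforms on solvable extensions of Carnot groups}, arXiv preprint, 2024.

\bibitem[NSW78]{NSW} A. Nagel, E. M. Stein and S. Wainger, \emph{Differentiation in lacunary directions}, Proc. Nat. Acad. Sci. U.S.A. 75 (1978).

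\bibitem[Sav98]{Savare} G. Savar\'e, \emph{Regularity results for elliptic equations in Lipschitz domains}, J. Funct. Anal. 152 (1998).

\bibitem[SV08]{SV} P. Sj\"ogren and M. Vallarino, \emph{Boundedness from $H^1$ to $L^1$ of Riesz transforms on a Lie group of exponential growth}, Ann. Inst. Fourier 58 (2008).

\bibitem[Ste70]{Stein} E. M. Stein, \emph{Topics in Harmonic Analysis Related to the Littlewood--Paley Theory}, Ann. of Math. Studies 63, Princeton University Press, 1970.

\end{thebibliography}

\end{document}
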